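\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{definition}{\par\medskip\noindent{\bf Definition.}}{\par\medskip}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Random normal matrices beyond the critical time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
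The normal matrix model with a polynomial potential needs a cut-off, and it describes Laplacian growth only up to a critical time. We show, for potentials of any degree, that the cut-off can be replaced by a complex integration cycle with an exponentially small error up to that time. We then determine the free energy of the resulting model at all times. It is governed by a family of real algebraic curves which continues Laplacian growth through all its singularities.
\end{abstract}
\maketitle

\section{Introduction}
Let $V(z)=t_1z+\dots+t_{d+1}z^{d+1}$ have degree $d+1\ge3$, and put $U(z)=|z|^2-2\RE V(z)$. The normal matrix model has the partition function
\[
Z_n^D=\frac1{n!}\int_{D^n}\prod_{i<j}|z_i-z_j|^2\prod_{i=1}^n\e^{-NU(z_i)}\dd^2z_i .
\]
According to Wiegmann, Zabrodin and their collaborators \cite{WZ,KKMWZ}, the eigenvalues fill, as $N\to\infty$ with $n/N\to t$, a droplet of area $\pi t$ with exterior harmonic moments $t_k$. The droplet therefore moves by Laplacian growth. The integral diverges for $D=\C$. Elbau and Felder \cite{EF} took $D$ compact and proved this picture for small $t$. The droplet is then bounded by a polynomial curve, which becomes singular in finite time, and they asked what happens to the eigenvalues afterwards.

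Once the droplet reaches $\partial D$, the answer depends on the arbitrary choice of $D$. Lee, Teodorescu and Wiegmann \cite{LTW} proposed an intrinsic continuation of the growth by algebraic curves of higher genus. Bleher and Kuijlaars \cite{BK} proposed a model without cut-off, which can be written as follows. Let $\Gamma_1,\dots,\Gamma_{d+1}$ be the rays on which $t_{d+1}x^{d+1}<0$, oriented outwards and numbered counterclockwise. For a matrix $\kappa$ with vanishing row and column sums, put $\Gamma_\kappa=\sum\kappa_{ij}\Gamma_i\times\bar\Gamma_j$ and
\begin{equation}\label{e-Z}
Z_n=\frac1{n!}\int_{\Gamma_\kappa^n}\prod_{i<j}(x_i-x_j)(y_i-y_j)\prod_{i=1}^n\e^{N(V(x_i)+W(y_i)-x_iy_i)}\dd x_i\dd y_i ,
\end{equation}
where $W=\bar V$ has the conjugate coefficients. We write $\langle\,\cdot\,\rangle$ for the normalized average and $M=\mathrm{diag}(x_i)$. The integrand is complex, so the usual variational principle does not apply. In this paper we connect \eqref{e-Z} with the cut-off model and find its large $N$ limit for all $t>0$.

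\begin{definition}
A time $t>0$ is \emph{subcritical} for $V$ and the compact set $D$ if there are a compact set $K_t$ of area $\pi t$ in the interior of $D$ and a constant $c_t$ such that, with
\[
G_t(z)=\frac1\pi\int_{K_t}\log|z-\zeta|\dd^2\zeta+c_t ,
\]
the function $U-2G_t$ is zero on $K_t$, non-negative on $D$ and positive on $\partial D$. We denote by $\Omega_t$ the unbounded component of $\C\setminus K_t$.
\end{definition}

Small times are subcritical in the setting of \cite{EF}. For a suitable $D$, so are all times before the first singularity of the polynomial curve (see Section 2).

\begin{definition}
A \emph{Boutroux curve} for $(t,V,W)$ is an irreducible algebraic curve in the $(x,y)$-plane with the following two properties. Its Riemann surface has exactly two points $\infty_x,\infty_y$ at infinity, with local coordinates $1/x$ and $1/y$, at which respectively
\begin{equation}\label{e-curve}
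y=V'(x)+\frac tx+\sum_{k\ge1}\frac{v_k}{x^{k+1}},\qquad x=W'(y)+\frac ty+O(y^{-2}).
\end{equation}
Moreover $\RE(y\dd x)=-\mathrm d\fu$ for a single-valued function $\fu$. We set $\ell=A-B$, where
\begin{align*}
\fu&=-\RE V(x)-t\log|x|+A+o(1)&&\text{at }\infty_x,\\
\fu&=\RE(W(y)-xy)+t\log|y|+B+o(1)&&\text{at }\infty_y .
\end{align*}
\end{definition}

\begin{thm}\label{t-main}
Suppose that all $t\in(0,T)$ are subcritical for $V$ and $D$. There is a Hermitian matrix $\kappa\ne0$, and for every $t>0$ there are a Boutroux curve $\Sigma_t$ for $(t,V,\bar V)$ and a positive measure $\mu_t$ of mass $t$ with moments $v_k$, compactly supported on finitely many analytic arcs, such that the following holds as $N\to\infty$, $n/N\to t$.
\begin{enumerate}
\item If $t<T$, then $Z_n=Z_n^D(1+O(\e^{-cN}))$ for some $c>0$. The curve $\Sigma_t$ contains the points $(z,\bar z)$, $z\in\partial\Omega_t$. The measure $\mu_t$ is supported in $\C\setminus\Omega_t$ and has the same logarithmic potential in $\Omega_t$ as the droplet.
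\item For every $t>0$ the curve $\Sigma_t$ is invariant under $(x,y)\mapsto(\bar y,\bar x)$. It is differentiable in $t$ at every $t>0$, and
\begin{equation}\label{e-darcy}
\partial_t\,y(x,t)\dd x=\omega_t ,
\end{equation}
where $\omega_t$ is the differential on $\Sigma_t$ with imaginary periods whose only poles are simple poles at $\infty_x,\infty_y$ with residues $-1,1$.
\item Let $F(t)=\int_0^t\ell(\Sigma_s)\dd s$. For every $t>0$, $\limsup N^{-2}\log|Z_n|\le F(t)$. There are sets $\mathcal X_N\subset\C$ of area at most $\e^{-\sqrt N}$ such that, if $V(z)$ is replaced by $V(z)+a_Nz$ with $a_N\to0$ and $a_N\notin\mathcal X_N$, then for every $t>0$
\[
\frac1{N^2}\log|Z_n|\to F(t),\qquad
\frac1N\log|\langle\det(z-M)\rangle|\to\int\log|z-\zeta|\dd\mu_t(\zeta),
\]
the second limit being in $\Lloc(\C)$.
\item With $\kappa$ fixed, $\Sigma_t$, $\mu_t$ and $F$ extend to all $(t_1,\dots,t_d)\in\C^d$, and $F$ is of class $C^1$. For $k\le d$ and every $t>0$,
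\[
\frac1N\langle\tr M^k\rangle=\frac1{N^2}\frac{\partial\log|Z_n|}{\partial t_k}\longrightarrow\frac{\partial F}{\partial t_k}=\int z^k\dd\mu_t(z)
\]
as distributions in $(t_1,\dots,t_d)$. The first equality specifies the meaning of the average at its poles.
\end{enumerate}
\end{thm}

If $\partial K_t$ is a polynomial curve with parametrization $h$, then $\Sigma_t$ is the rational curve $(h(w),\bar h(1/w))$, $\omega_t=\mathrm dw/w$, and \eqref{e-darcy} is Darcy's law. So $\Sigma_t$ is a global continuation of Laplacian growth of the kind proposed in \cite{LTW}. The theorem assumes no symmetry of $V$ and no regularity of $\Sigma_t$, and it includes all critical times.

The model \eqref{e-Z} has been analyzed before the critical time for the cubic monomial \cite{BK}, for other monomials \cite{KLG} and for a cubic plus a real linear term \cite{BS}. Bleher and Kuijlaars conjectured that for every $V$ some $\kappa$ reproduces the cut-off model at small times, with zeros on a tree-like mother body as in \cite{El}. Part (i) gives this up to the critical time, except for the shape of the support. The closest result past the critical time is that of Kuijlaars and Tovbis \cite{KT}. For $V=z^3/3$ they constructed the Boutroux curve and found strong asymptotics of the orthogonal polynomials up to a second critical time. They also had to exclude exceptional indices. Eynard and Oukassi \cite{EO} constructed Boutroux curves with prescribed poles, without identifying the one which governs a given integral. For one-matrix analogues see \cite{Be,KuS}.

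Section 2 removes the cut-off by Morse theory. In Section 3 we replace the equilibrium problem by a harmonic map problem, from which Section 4 obtains the curve and its equation of motion. Section 5 gives estimates for orthogonal polynomials which hold even where $Z_n$ vanishes. In Section 6 we combine them with the Toda equations to find the free energy. Section 7 lists what remains open.

\section{Removing the cut-off}
We fix $t_{d+1}$ and allow $W(y)=\tilde t_1y+\dots+\tilde t_dy^d+\bar t_{d+1}y^{d+1}$ to be independent of $V$. The parameter $\theta=(t_k,\tilde t_k)_{k\le d}\in\C^{2d}$ is called \emph{real} if $W=\bar V$. Put
\[
\cL(p)=\int_{\Gamma_\kappa}p(x,y)\,\e^{N(V(x)+W(y)-xy)}\dd x\dd y .
\]
By the formulas of Andr\'eief and Heine, $Z_n=\det(\cL(x^iy^j))_{0\le i,j<n}$, and if $Z_n\neq0$ then $P_n(x)=\langle\det(x-M)\rangle$ is the monic polynomial of degree $n$ with $\cL(P_ny^k)=0$ for $k<n$.

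We often use the following facts \cite[Theorem 4.1.9]{Ho}. A sequence of subharmonic functions $\varphi_N$ on a domain, locally bounded above, has a subsequence tending to $-\infty$ or converging in $\Lloc$ to a subharmonic $\varphi$. If $\varphi\le f$ with $f$ continuous, then $\varphi_N\le f+o(1)$ on compact sets (Hartogs' lemma).

\begin{thm}\label{t-cut}
Under the hypothesis of Theorem \ref{t-main} there is a Hermitian $\kappa\ne0$ with the following property. For each $t<T$ there is $c>0$ such that, for large $N$ and polynomials $p,q$ of degree at most $tN$,
\begin{equation}\label{e-cut}
\Big|\cL\big(p(x)\bar q(y)\big)-\int_Dp(z)\overline{q(z)}\,\e^{-NU}\dd^2z\Big|\le\e^{-cN}\|p\|\,\|q\| ,
\end{equation}
with norms in $L^2(D,\e^{-NU})$. For fixed $t$ this holds uniformly for real $\theta$ near the given one.
\end{thm}

For the proof put $\mathcal E=U-2G_t$ and consider the $C^1$ function
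\begin{align*}
\Phi_t(x,y)&=\RE\big(xy-V(x)-\bar V(y)\big)-G_t(x)-G_t(\bar y)\\
&=\tfrac12\big(\mathcal E(x)+\mathcal E(\bar y)-|x-\bar y|^2\big).
\end{align*}
It tends to $+\infty$ along $\Gamma_\kappa$, so $\Gamma_\kappa$ defines a class in $H_2(\C^2,\{\Phi_t>0\};\C)$.

\begin{lemma}\label{l-morse}
Every class in this group is of the form $[\Gamma_\kappa]$.
\end{lemma}
\begin{proof}
Write $\Phi=\Phi_t$ and $\Phi^0=-\RE(t_{d+1}x^{d+1}+\bar t_{d+1}y^{d+1})$. Outside a ball, $|\nabla\Phi^0|\ge1$ and $|\nabla\Phi-\nabla\Phi^0|\le\frac12|\nabla\Phi^0|$. For large $m$ the flow of $\nabla\Phi^0/|\nabla\Phi^0|$ therefore preserves $\{\Phi>m\}$ and $\{\Phi^0>m\}$, and carries compact subsets of either into their intersection. So these three sets have the same homology. The group $H_2(\C^2,\{\Phi^0>m\})$ consists of the classes $[\Gamma_\kappa]$, by Pham's description of the Milnor fibre of a sum of powers as a join \cite{Ph}. By the exact sequence of a triple, it now suffices to show that $H_1(\{\Phi>\varepsilon\},\{\Phi>m\})=0$ for arbitrarily small $\varepsilon>0$.

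On $K_t$ we have $\mathcal E=0$ and $\nabla\mathcal E=0$. Hence a critical point of $\Phi$ with $x\in K_t$ or $\bar y\in K_t$ satisfies $x=\bar y$ and $\Phi=0$. All other critical points lie in the open set where $\Phi$ is pluriharmonic. There they form a complex analytic set on which $\Phi$ is locally constant. Those with $\Phi\ge\varepsilon$ form a compact analytic set, which is finite, and we may assume that $\varepsilon$ is a regular value.

Adding near these points the real part of a small generic linear function makes the critical points non-degenerate. The function is still pluriharmonic near them, so they have index $2$. The Palais--Smale condition holds, and Morse theory for $C^1$ functions \cite[Chapter I]{Ch} shows that the relative homology is concentrated in degree $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-cut}]
Take a finite union of squares $D'\subset D$ whose interior contains all zeros of $\mathcal E$ in $D$, and embed it by $z\mapsto(z,\bar z)$. It defines a class $[D]\in H_2(\C^2,\{\Phi_t>0\})$ which does not depend on $D'$. By the lemma, the matrices with $[\Gamma_\kappa]=\frac\ii2[D]$ form a non-empty affine space.

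For $t<t'$ the maximum principle on $\C\setminus K_{t'}$ gives $G_t\le G_{t'}$, so $\{\Phi_{t'}>0\}\subset\{\Phi_t>0\}$. The affine spaces thus decrease with $t$. Being finite dimensional, they have a common point $\kappa$.

The mean value inequality on disks of radius $1/N$ gives $|p|\le CN\|p\|\e^{NG_t}$ on $K_t$. The maximum principle extends this bound to $\C$. So the integrand of $\cL(p\bar q)$ is at most $CN^2\|p\|\|q\|\e^{-N\Phi_t}$.

On $D$ we have $\frac\ii2\mathrm dx\wedge\mathrm dy=\mathrm d^2z$. By Stokes' theorem, the difference in \eqref{e-cut} is a sum of integrals over $D\setminus D'$, over a fixed compact chain in $\{\Phi_t>0\}$, and over the distant part of $\Gamma_\kappa$. On all of these $\Phi_t\ge c'(1+|x|+|y|)^{d+1}$ with $c'>0$. This proves \eqref{e-cut}, and the margin absorbs a small change of $\theta$. Finally, \eqref{e-cut} for $\kappa$ implies it for the adjoint $\kappa^*$, so we may replace $\kappa$ by $(\kappa+\kappa^*)/2$. It also forces $\kappa\neq0$.
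\end{proof}

\begin{cor}\label{c-cut}
For $t<T$ and $n\le tN$ we have $Z_n=Z_n^D(1+O(\e^{-cN/2}))$ and $|\log Z_n|\le CnN$, uniformly for real $\theta$ near the given one. If $n/N\to t<T$, then $\frac1N\log|P_n|\to G_t-c_t$ in $\Lloc(\Omega_t)$.
\end{cor}
\begin{proof}
Use \eqref{e-cut} in an orthonormal basis to compare the determinants. The number $Z_n^D$ is a product of $n$ minimal squared norms of monic polynomials, each between $\e^{-CN}$ and $\e^{CN}$.

By \eqref{e-cut} at a time in $(t,T)$, $\|P_n\|$ is minimal among monic polynomials up to a factor $1+o(1)$. Compare with monic polynomials whose zeros equidistribute in $K_t$. Hartogs' lemma and $2G_t\le U$ give $\|P_n\|\le\e^{-Nc_t+o(N)}$. Hence $\frac1N\log|P_n|-\frac n{Nt}(G_t-c_t)\le o(1)$ on $K_t$. This function is subharmonic in $\Omega_t\cup\{\infty\}$ and vanishes at $\infty$, so it tends to zero.
\end{proof}

\noindent{\it Example.} Suppose that the polynomial curves of \cite{EF} continue as a smooth family of smooth simple curves for $0<t<T$, and let $K_t$ be their closed interiors. Then $U=2G_t$ on $K_t$ for a suitable $c_t$ \cite[Section 6.1]{EF}. As the moments are constant, the normal velocity is $\pi$ times the density of harmonic measure. So $K_t$ increases strictly and $\partial_tG_t$ is the Green function of $\Omega_t$. The formulas for the area and the top moment in \cite[Proposition 5.2]{EF} show that $\bigcup K_t$ is bounded. Let $D$ be its closure. On $D$ we have $U-2G_t\ge2(G_{t'}-G_t)$ for $t<t'<T$, and the right side is positive off $K_t$. Thus every $t<T$ is subcritical.

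\section{The harmonic map}
From now on $\kappa\ne0$ and $\theta$ are arbitrary. In this section and the next, estimates are uniform for bounded $t>0$ and bounded $\theta$. The link between buildings and exponential asymptotics of differential equations is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}.

\subsection{The target space}
Let $X$ be a finite dimensional complex vector space. A basis $(e_i)$ and real \emph{weights} $u_i$ define a function
\[
u\Big(\sum a_ie_i\Big)=\max\{u_i: a_i\ne0\}
\]
on $X$, and the basis is called \emph{adapted} to $u$. The sublevel sets of $u$ form a flag. Let $\cB$ be the set of all such functions. Those with a given adapted basis form an \emph{apartment}, which is a Euclidean space. Any two points lie in a common apartment, and this defines their distance and their scalar product $(u,u')$. The space $\cB$ is the product of $\R$ and the cone over the Tits building of $X$. It is a complete CAT(0) space and a Euclidean building \cite{KL}.

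Put $|u|^2=\sum u_i^2$ and $\tr u=\sum u_i$. Let $u^*$ be the function on $X^*$ with weights $-u_i$ in the dual basis. The values of $u$ and $u^*$ and the ordered weights are $1$-Lipschitz functions of $u$. For a subspace $X'$ put $\deg_{X'}u=\tr(u|_{X'})$. By Gaussian elimination,
\begin{equation}\label{e-deg}
\deg_{X'}u=\max_J\sum_{j\in J}u_j ,
\end{equation}
where $J$ runs over the non-zero Pl\"ucker coordinates of $X'$ in an adapted basis. Comparing two points in a common apartment also gives:
\begin{itemize}
\item[(F)] If the weights of $u$ differ pairwise by more than $2\dist(u,u')$, then $u$ and $u'$ have the same flag and the same adapted bases.
\end{itemize}

A map from a plane domain to $\cB$ is \emph{harmonic} if it locally minimizes energy. We quote the following results. The last one is the extension of the Gromov--Schoen theorem \cite{GS} to buildings which are not locally finite.

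\begin{thm}\label{t-quoted}
\begin{enumerate}
\item Lipschitz boundary values on a circle have a harmonic extension, continuous on the closed disk \cite{KS,Se}.
\item The Lipschitz constant of a harmonic map on a disk $B_r$ is at most $C/r$ times the square root of its energy on $B_{2r}$ \cite[Theorem 2.4.6]{KS}.
\item Outside a closed set $\cS$ of Hausdorff dimension zero, every point has a neighborhood which is mapped into one apartment \cite[Theorem 1.1]{BDM}.
\end{enumerate}
\end{thm}

A disk mapped into one apartment, together with a basis defining that apartment, will be called a \emph{chart}. In a chart the weights are harmonic functions.

\begin{lemma}\label{l-remove}
Let $\varphi\in\Lloc$ be subharmonic outside a closed set $\cS$ of zero length. Suppose that, locally uniformly, on each disk of small radius $\rho$ it differs from a subharmonic function by $O(\rho)$. Then $\Delta\varphi\ge0$.
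\end{lemma}
\begin{proof}
Let $\psi\ge0$ be a test function. The partition of unity of \cite[Lemma 3.1]{HP} gives functions $\chi_i\ge0$ supported in disks of radii $\rho_i$, with $\sum\rho_i<\varepsilon$ and $|\nabla^k\chi_i|\le C\rho_i^{-k}$ for $k\le2$, such that $\sum\chi_i\le1$ with equality near $\cS\cap\operatorname{supp}\psi$. Then $\int\varphi\,\Delta(\psi\chi_i)\ge-C\rho_i$, and $\psi(1-\sum\chi_i)$ contributes a non-negative amount. Let $\varepsilon\to0$.
\end{proof}

The lemma applies in particular to Lipschitz functions. Since the distance is convex on a product of two apartments, $\dist(u,u')$ is subharmonic for harmonic maps $u,u'$. Likewise $|u|$ and $u^*(\alpha)$, $\alpha\in X^*\setminus0$, are subharmonic, and $\tr u$ is harmonic. Comparison with harmonic extensions shows that locally uniform limits of harmonic maps are harmonic. Finally $\Delta|u|^2\ge2|\nabla u|^2$, so that for any constant $c$
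\begin{equation}\label{e-lip}
\operatorname{Lip}(u|_{B_r})^2\le Cr^{-4}\int_{B_{3r}}\big||u|^2-c\big|\dd^2x .
\end{equation}

\subsection{The boundary condition}
Let $H=\{c\in\C^{d+1}:\sum c_j=0\}$. We identify $c\in H$ with the contour $\sum c_j\bar\Gamma_j$ and define $\Psi(x):H\to\C^d$ by
\[
\Psi(x)c=\Big(\int_cy^k\e^{N(W(y)-xy)}\dd y\Big)_{k=0}^{d-1}.
\]
Let $y_1(x),\dots,y_d(x)$ be the roots of $W'(y)=x$, and $\phi_j=W(y_j)-xy_j$. Near a point $x_0$ where the roots are distinct, $H$ has a basis $c^1,\dots,c^d$ with
\begin{equation}\label{e-saddle}
\Psi(x)c^j=N^{-1/2}\e^{N\phi_j(x)}\big(b_j(x)(1,y_j,\dots,y_j^{d-1})+O(1/N)\big),\qquad b_j\ne0,
\end{equation}
uniformly also for nearby $\theta$. Indeed, take the steepest descent paths of $\e^{\ii\varepsilon}(W(y)-x_0y)$ through the saddle points, for a small generic $\varepsilon$. Laplace's method gives \eqref{e-saddle}, and the Vandermonde determinant shows that these paths are independent. Hence $u_H(x)(c)=\lim\frac1N\log|\Psi(x)c|$ exists and has the harmonic weights $\RE\phi_j$ in this basis.

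Put $X=\C\oplus H$. Let $\kappa_i\in H$ be the rows of $\kappa$, let $\sigma_i=\kappa_1+\dots+\kappa_i$, and let $S_i$ be the sector from $\Gamma_i$ to $\Gamma_{i+1}$. For $x\in\overline{S_i}$ with $|x|\ge R$, let $u^0(x)\in\cB$ have the adapted basis $e_0=(1,-\sigma_i)$, $e_j=(0,c^j)$ and the weights
\[
w_0=-\RE V(x)-t\log|x|,\qquad w_j=\RE\phi_j(x)+\tfrac td\log|x|\quad(1\le j\le d).
\]
For large $R$, $w_0$ is the largest weight near the rays, so the definitions from adjacent sectors agree there. Thus $u^0$ is locally a harmonic map into an apartment. Its trace $\RE(\sum\phi_j-V)$ is a harmonic polynomial.

Given $R_1>R$, write $\fM(\varphi)$ for the mean of $\varphi$ on $|x|=\e R_1$ minus its mean on $|x|=R_1$. Clearly $\fM(\deg_Hu^0)=t$.

\begin{lemma}\label{l-stable}
If $R_1$ is large, then $\fM(\deg_{X'}u^0)\ge1$ for all subspaces $X'\neq0,H,X$.
\end{lemma}
\begin{proof}
Each difference $w_i-w_j$ is the real part of a holomorphic function asymptotic to $cx^\rho$, with $c\ne0$ and $\rho>1$. So, for large $R$, two weights cross on a circle $|x|=r\ge R$ only with angular derivatives which differ by at least $1$. Between crossings the maximizing set $J$ in \eqref{e-deg} is unique and constant.

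Suppose that $J$ does not change at any crossing. A turn around the circle permutes $\phi_1,\dots,\phi_d$ cyclically, so $J=\{1,\dots,d\}$ or $J=\{0\}$. In the first case a point of $\Gamma_1$, where $w_0$ is largest, shows that $X'=H$. In the second case the bisector of $S_i$, where $w_0$ is smallest, shows that $X'=\C(1,-\sigma_i)$ for every $i$. This means $\kappa=0$.

So $J$ changes somewhere on every circle. The admissible sets in \eqref{e-deg} are the bases of a matroid, and a non-optimal basis can be improved by a single exchange. Hence the angular derivative of $\deg_{X'}u^0$ jumps upwards by at least $1$ at such a point. As $\deg_{X'}u^0$ is locally a maximum of harmonic functions, its circular mean has second derivative at least $1/2\pi$ with respect to $\log r$. The first derivative at $r=R$ is bounded independently of $X'$, and the lemma follows.
\end{proof}

\subsection{Existence}
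The next proof follows a familiar scheme for harmonic metrics \cite{Si}: a divergent sequence would produce a destabilizing subspace.

\begin{proposition}\label{p-exist}
For every $t>0$ there is a harmonic map $u:\C\to\cB$ with $\tr u=\tr u^0$ and $\dist(u,u^0)\le C$ on $|x|\ge R$.
\end{proposition}
\begin{proof}
Let $u$ be the harmonic map on $|x|\le\varrho$ with boundary values $u^0$. It has the required trace. The function $\delta=\dist(u,u^0)$ is subharmonic on $R<|x|<\varrho$ and vanishes on the outer circle. With $m=\max_{|x|\le R}|u|$ we therefore have
\begin{equation}\label{e-delta}
\delta\le m+C,\qquad\fM(\delta)\le0,\qquad\fM(\delta^2)\le0 .
\end{equation}

\emph{Step 1: $m$ stays bounded as $\varrho\to\infty$.} Suppose that $m,\varrho\to\infty$ along a sequence with bounded $t,\theta$. Any limit of $|u|/m$ is subharmonic on $\C$ and at most $1$, hence constant. By Hartogs' lemma the constant is $1$. By \eqref{e-lip}, $\dist(u(x),u(0))=o(m)$ on compact sets. With $\xi=u(0)/|u(0)|$, the identity $\delta^2=|u|^2-2(u,u^0)+|u^0|^2$ then gives
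\[
\delta=|u|-(\xi,u^0)+o(1)
\]
on compact sets. Let $\lambda_0\le\dots\le\lambda_d$ be the weights of $\xi$. Since $|\xi|=1$ and $\tr\xi\to0$, the difference $\lambda_d-\lambda_0$ is bounded below. In a common apartment one finds
\[
-(\xi,u^0)=-\lambda_d\tr u^0+\sum_{k=1}^d(\lambda_k-\lambda_{k-1})\deg_{X_k}u^0,\qquad X_k=\{\xi<\lambda_k\}.
\]
Apply $\fM$, using $\fM(|u|)\ge0$, \eqref{e-delta} and Lemma \ref{l-stable}. All gaps $\lambda_k-\lambda_{k-1}$ with $X_k\ne H$ must tend to zero. Thus eventually $X_d=H$, and $\lambda_d-\lambda_{d-1}$ is bounded below.

It follows that on the disk $|x|<3R_1$ the largest weight $q$ of $u$ is simple, tends to $+\infty$, and satisfies $\{u<q\}=H$. So $q$ is harmonic there, and $u$ is the direct sum of $u|_H$ and of the weight $q$ on \emph{any} complement of $H$. Let $\delta'$ be the distance between the trace-free parts of $u|_H$ and $u_H$. It is bounded and subharmonic outside a finite set, so it extends subharmonically to the whole disk. Since $\tr u=\tr u^0$,
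\[
\delta^2=(1+\tfrac1d)(h+t\log|x|)^2+\delta'^2,\qquad h=q+\RE V .
\]
Here $h$ is harmonic on the disk, $h(0)>0$ and $t>0$. So the circular mean of $(h+t\log|x|)^2$ increases strictly for $r\ge1$. Then $\fM(\delta^2)>0$, contrary to \eqref{e-delta}.

\emph{Step 2: convergence.} Choose a narrow sector $\Delta$ in which all $|w_i-w_j|$, $i\ne j$, tend to infinity, and a closed disk $O\subset\Delta$ far from the origin. By Step 1 and (F), all our maps send $O$ into a bounded part of one apartment. So a subsequence converges uniformly on $O$.

The distance between two of the maps is subharmonic, bounded by a fixed constant on a disk of arbitrarily large radius, and small on $O$. By the two-constants theorem it is small on compact sets. The subsequence is thus locally uniformly Cauchy, and its limit is the required map.
\end{proof}

\section{The curve and its evolution}
\subsection{The curve}
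Let $u$ be as in Proposition \ref{p-exist}. In a chart put $\eta_i=-2\partial_xu_i$ and $E(x,y)=\prod_{i=0}^d(y-\eta_i(x))$.

\begin{proposition}\label{p-curve}
$E$ is an irreducible polynomial and defines a Boutroux curve $\Sigma$ for $(t,V,W)$. The weights of $u(x)$ are the values of a primitive $\fu$ over $x$. The map $u$ is unique and depends continuously on $(t,\theta)$.
\end{proposition}
\begin{proof}
The weights in overlapping charts agree up to order. So the coefficients of $E$ are holomorphic off $\cS$. By \eqref{e-lip}, $|\eta_i|\le C(1+|x|)^d$. Sets of zero length are removable for bounded holomorphic functions, so $E$ is a polynomial, of bounded degree and with bounded coefficients.

Far out in $\Delta$, the maps $u$ and $u^0$ lie in one apartment by (F), and the $u_i-w_i$ are bounded. The Puiseux series of the $\eta_i$ therefore satisfy
\[
\eta_0=V'+\frac{t+\beta_0}x+o(1/x),\qquad\eta_j=y_j+\frac{\beta_j-t/d}{x}+o(1/x),\qquad\RE\beta_i=0 .
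\]
In particular they are distinct, and the curve $E=0$ has two points at infinity.

The weights define a function $\fu$ with $\mathrm d\fu=-\RE(y\dd x)$ outside a closed set of zero length on this curve. Such a set disconnects no disk, so $\fu$ extends harmonically to all finite points. Hence the residues of $y\dd x$ are real, and $\beta_i=0$. This gives \eqref{e-curve}. The residue at $\infty_x$ is $-t\ne0$, so the component containing $\infty_x$ also contains $\infty_y$. The curve is thus irreducible.

If $u'$ is another solution, then $\dist(u,u')$ is bounded and subharmonic, hence constant. Far out in $\Delta$ its square is $\sum(u_i-u_i')^2$, so each harmonic function $u_i-u_i'$ is constant. Then the two curves coincide and $\fu-\fu'$ is constant. The traces show that the constant is zero, so $u=u'$. Step 2 of the previous proof applies equally to solutions with convergent parameters. Together with uniqueness it gives continuity.
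\end{proof}

The discriminant of $E$ with respect to $y$ has fixed degree and leading coefficient, so its zeros lie in a fixed disk $|x|<R_2$. Outside this disk we label the weights by the branches $\eta_i$. Then $u_i-w_i$ is harmonic and uniformly bounded, and it tends to $A$ for $i=0$ and to a constant $B'$ for $i\ge1$. If $\tau$ is the leading coefficient of $W'$, then
\begin{equation}\label{e-AB}
A+dB'=0,\qquad B=B'+\tfrac td\log|\tau| .
\end{equation}
The numbers $A,B',v_k$ are given by integrals over a fixed circle. So $\ell$ and $v_k$ are continuous in $(t,\theta)$, and $\ell$ stays bounded as $t\to0$.

Let $u^1$ be defined like $u^0$, with the weights $w_0+A$ and $w_j+B'$. The function $\dist(u,u^1)$ is bounded and subharmonic near infinity, and it tends to zero in $\Delta$. The mean value inequality at $\infty$ gives
\begin{equation}\label{e-u1}
\dist(u(x),u^1(x))\to0\qquad(x\to\infty).
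\end{equation}

Let $\alpha_0\in X^*$ be the first coordinate. Put $g=u^*(\alpha_0)-\RE V$ and $\mu_t=\frac1{2\pi}\Delta g\ge0$. The curves on which two weights of $u$ agree will be called \emph{walls}. They are level curves of non-constant harmonic functions on finite covers of $\C$, so a compact set meets them in finitely many analytic arcs.

\begin{lemma}\label{l-mu}
The measure $\mu_t$ has mass $t$ and moments $v_k$, and $g=\int\log|x-z|\dd\mu_t(z)-A$. Its support lies in the walls and in a fixed disk.
\end{lemma}
\begin{proof}
The function $q=-u^*(\alpha_0)$ is continuous and everywhere equal to one of the weights. So $g$ is harmonic off the walls. Also $|q-w_0|\le C$ for $|x|\ge R$. On a large circle, $q\ne u_0$ is therefore possible only inside the arcs where $|\RE t_{d+1}x^{d+1}|\le\frac12|t_{d+1}x^{d+1}|$. On such an arc all $u_j-u_0$, $j\ge1$, are monotone in the same sense. So $q-u_0$ is monotone, and it vanishes at both ends. Thus $g=-u_0-\RE V$ outside a fixed disk, and the rest follows from \eqref{e-curve}.
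\end{proof}

\subsection{The equation of motion}
We now verify the Whitham equations of Krichever \cite{Kr}, including at parameters where the genus changes.

\begin{proposition}\label{p-whitham}
The function $\fu$, at fixed $x$ away from the zeros of the discriminant, is differentiable in $(t,V)$, and so are $A,B,v_k$. Its derivative $\dot\fu$ in the direction $(\dot t,\dot V)$ is harmonic at all finite points of the Riemann surface of $\Sigma$, with singular parts $-\RE\dot V-\dot t\log|x|$ at $\infty_x$ and $\dot t\log|y|$ at $\infty_y$. In particular \eqref{e-darcy} holds.
\end{proposition}
\begin{proof}
Let $(t',V')$ run through a sequence tending to $(t,V)$; in this proof primes refer to that sequence. Put
\[
\varepsilon=\sup_O\dist(u',u)+|t'-t|+|V'-V|,
\]
which tends to zero. On a smaller disk inside $O$ we have $\eta_i'-\eta_i=O(\varepsilon)$. Since the degrees are bounded, the coefficients of $E'-E$ are $O(\varepsilon)$. Integrate along paths starting over $O$. This shows that $(\fu'-\fu)/\varepsilon$ is locally bounded on $\Sigma$ minus the fibres over the zeros of the discriminant. Along a subsequence it converges to a harmonic function $\dot\fu$, and $(t'-t,V'-V)/\varepsilon\to(\dot t,\dot V)$.

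We claim that $\dot\fu$ is bounded near the omitted fibres. Take a large circle transversal to the walls of $u$, and remove the points within $C\varepsilon$ of the walls. If $C$ is large, both maps have distinct weights in the same order on each remaining arc. Their flags are constant along the arc and agree at its midpoint, by (F). So $\dist(u',u)=O(\varepsilon)$ on these arcs. The Lipschitz bound extends this to the circle, and the maximum principle extends it to the disk. Ordered weights are $1$-Lipschitz, which proves the claim.

So $\dot\fu$ is harmonic at all finite points. Near infinity, the difference quotients of $u_i-w_i$ converge uniformly by the maximum principle. This gives the singular parts, and the convergence of the difference quotients of $A,B,v_k$. The singular parts and the trace determine $\dot\fu$ as a linear function of $(\dot t,\dot V)$. In particular $(\dot t,\dot V)=0$ would give $\dot\fu=0$, contradicting the definition of $\varepsilon$. Hence $\varepsilon=O(|t'-t|+|V'-V|)$, and differentiability follows. For $\dot t=1$ and $\dot V=0$ we get $-2\partial\dot\fu=\omega_t$.
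\end{proof}

\begin{cor}\label{c-tau}
The function $F(t,\theta)=\int_0^t\ell(s,\theta)\dd s$ is continuous. Its derivative in the direction $\dot V=cx^k$, $1\le k\le d$, with $W$ fixed, is $\RE(cv_k)$.
\end{cor}
\begin{proof}
At $\infty_x$ we have
\[
\partial_t\fu=-\log|x|+\partial_tA+\RE\sum_j\frac{\partial_tv_j}{jx^j},\qquad\dot\fu=-\RE(cx^k)+\dot A+o(1).
\]
At $\infty_y$ we have $\partial_t\fu=\log|y|+O(1)$ and $\dot\fu=\dot B+o(1)$. Green's identity for these two harmonic functions gives $\dot\ell=\RE(c\,\partial_tv_k)$. For the family $V+scx^k$, $s\in\R$, the form $\ell\dd t+\RE(cv_k)\dd s$ is thus differentiable and closed. By Goursat's argument it integrates to zero around rectangles. Let one side tend to $t=0$, where $v_k=O(t)$ by Lemma \ref{l-mu}.
\end{proof}

\section{Orthogonal polynomials}
In this section $n/N\to t>0$, and the parameter in $\cL$ is $\theta_N\to\theta$. Limiting objects refer to $(t,\theta)$, and $\hbar=1/N$. Let $P=\sum p_ix^i$ be \emph{any} non-zero polynomial of degree at most $n$ with $\cL(Py^k)=0$ for $k<n$. Such a polynomial always exists, but $p_n$ and $\cL(Py^n)$ may vanish. We show that a bounded number of neighboring coefficients always makes up for this.

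\begin{thm}\label{t-window}
There is $k_0$, depending only on $d$, such that the numbers
\[
p^*=\max_{0\le j\le k_0}|p_{n-j}|,\qquad m^*=\max_{0\le j\le k_0}|\cL(Py^{n+j})|
\]
are non-zero for large $N$, and
\[
\frac1N\log\frac{m^*}{p^*}\to\ell,\qquad\frac1N\log\frac{|P(x)|}{p^*}\to\int\log|x-z|\dd\mu_t(z)\quad\text{in }\Lloc .
\]
\end{thm}

\subsection{Entire functions controlled by the harmonic map}
\begin{proposition}\label{p-section}
Let $s=s_N:\C\to X$ be entire. Suppose that $\hbar\log|s|$ is locally uniformly bounded above, that $\max_{|x|\le1}|s|\ge\e^{-CN}$, and that
\[
\limsup\hbar\log|\alpha(s(x))|\le u^0(x)^*(\alpha)+C
\]
for all $\alpha\in X^*$ and almost all $|x|>R$. Then, after multiplication of $s$ by constants of size $\e^{O(N)}$, $\hbar\log|\alpha(s)|\to u^*(\alpha)$ in $\Lloc$ for every $\alpha\ne0$. The same holds with $X,u,u^0$ replaced by their duals.
\end{proposition}
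\begin{proof}
It suffices to prove this along a subsequence of any subsequence. Cover $\C\setminus\cS$ by countably many charts. Take a countable set of covectors containing their dual bases and the given $\alpha$. We may assume that for each $\beta$ in this set $\hbar\log|\beta(s)|$ tends to a subharmonic function $\gamma_\beta$ or to $-\infty$. The limit for a linear combination is at most the largest of the limits for its terms. Therefore
\[
\Lambda=\sup_\beta\big(\gamma_\beta-u^*(\beta)\big)
\]
equals $\max_i(\gamma_{e_i^*}+u_i)$ in each chart, and is subharmonic off $\cS$.

Replacing $u(x)$ by a constant $u(x_1)$, $x_1\notin\cS$, turns $\Lambda$ into a subharmonic function on $\C$ and changes it by $O(|x-x_1|)$. By Lemma \ref{l-remove}, $\Delta\Lambda\ge0$ on $\C$. As $\Lambda$ is essentially bounded above, it is constant off $\cS$. We normalize $s$ so that the constant is $0$.

In a chart, each function $\gamma_{e_i^*}+u_i\le0$ is either identically zero or everywhere negative. Call the sheet $i$ \emph{active} in the first case. Some sheet is active. At a point off the walls, let $i$ be the index with $u^*(\beta)=-u_i$. Then $\beta$ involves $e_i^*$, and every other $e_j^*$ occurring in $\beta$ has $\gamma_{e_j^*}\le-u_j<-u_i$. So $\gamma_\beta=u^*(\beta)$ at this point if and only if $i$ is active.

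This shows that activity does not depend on the chart. It is thus a locally constant property on $\Sigma$ minus a closed set of zero length. That set is connected, because $\Sigma$ is irreducible. So all sheets are active, and $\gamma_\alpha=u^*(\alpha)$ almost everywhere.
\end{proof}

\begin{lemma}\label{l-symbol}
If $f_N$ are holomorphic on a disk and $\hbar\log|f_N|\to\gamma$ in $\Lloc$ with $\gamma$ harmonic, then $(\hbar\partial)^bf_N/f_N\to(2\partial\gamma)^b$ locally in measure.
\end{lemma}
\begin{proof}
On a smaller disk write $f_N=\e^{Nk_N}\prod(x-z_j)$. There are $o(N)$ zeros, and $k_N'\to2\partial\gamma$ locally uniformly. Applying $(\hbar\partial)^b$ to the product multiplies its modulus by at most $(\hbar\sum|x-z_j|^{-1})^b$. For $b\ge1$ this tends to zero in measure.
\end{proof}

\subsection{The vector of Cauchy transforms}
The next construction is one row of the Riemann--Hilbert problem of \cite{KM}. We have $\hbar\Psi'=\mathcal A\Psi$ for a companion matrix $\mathcal A(x)$ of degree one. By \eqref{e-saddle} and the maximum principle, $\Psi$ is invertible for large $N$, with $|\Psi^{-1}|\le\e^{CN}$ on compact sets. A direct estimate gives $|\Psi(x)|\le\e^{CN(1+|x|)^{3/2}}$. Put $f=P\e^{NV}$ and
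\[
Y(x)=\frac1{2\pi\ii}\sum_i\int_{\Gamma_i}\frac{f(z)\Psi(z)\kappa_i}{z-x}\dd z,\qquad
s=\big(f,\ \Psi^{-1}Y-f\sigma_i\big)\quad\text{in }S_i .
\]
The jumps of $s$ cancel and its singularity at $0$ is at most logarithmic, so $s$ is entire.

Let $\mathcal Tq=W'q+\hbar q'$, an operator which raises the degree by $d$. Integration by parts in $y$ shows that
\begin{equation}\label{e-ma}
\mathbf m_a:=\sum_i\int_{\Gamma_i}z^af\,\Psi\kappa_i\dd z=\big(\cL(P\,\mathcal T^ay^k)\big)_{k=0}^{d-1}.
\end{equation}
Hence $\mathbf m_a=0$ for $a<\nu=\lfloor n/d\rfloor$, and $x^\nu Y$ is the Cauchy transform with $z^\nu f$ in place of $f$. If $\max_{|x|\le1}|P|=1$, it follows that
\[
|P(x)|\le\max(1,|x|)^n,\qquad|x^\nu Y(x)|\le\e^{CN}\big/\dist\big(x,\textstyle\bigcup\Gamma_i\big).
\]
Now $s=fe_0+(0,\Psi^{-1}Y)$, so these bounds and \eqref{e-saddle} give the hypotheses of Proposition \ref{p-section}. Near the rays, the local upper bound comes from the mean value inequality for $\log|s|$. From now on $P$ is normalized as in the conclusion of that proposition. In particular
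\begin{equation}\label{e-Pg}
\hbar\log|P|\to g .
\end{equation}

\begin{lemma}\label{l-wronski}
Let $F_b$, $0\le b\le d+1$, be $\e^{-NV}\det\Psi$ times the determinant of the vectors $(\hbar\partial)^js$ with $0\le j\le d+1$, $j\ne b$. The $F_b$ are polynomials of degree bounded in terms of $d$, and some coefficient of $F_{d+1}$ has modulus at least $\e^{-o(N)}$.
\end{lemma}
\begin{proof}
By row operations, $F_b$ is the determinant with the columns
\begin{equation}\label{e-col}
\big((\hbar\partial+V')^jP,\ (\hbar\partial-\mathcal A)^jY\big).
\end{equation}
Fix $N$. Turning the rays slightly shows that $Y|_{S_i}$ is $O(x^{-\nu})$ in a larger sector. Since $0\le n-d\nu<d$, the entire function $F_b$ has polynomial growth of bounded order.

In a chart, let $s_i$ be the coordinates of $s$. Then $\hbar\log|s_i|\to-u_i$. By Lemma \ref{l-symbol}, $\det((\hbar\partial)^js_i)_{i,j\le d}/\prod s_i$ tends in measure to the non-zero Vandermonde determinant of the $\eta_i$. So $\hbar\log|F_{d+1}|\to\RE(\sum\phi_j-V)-\tr u=0$ in measure on a disk.
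\end{proof}

\begin{proof}[Proof of Theorem \ref{t-window}]
We prove two upper bounds, and then use the Wronskian, as in Shidlovsky's lemma, to see that both are attained.

For any fixed $k_0$, \eqref{e-Pg}, Hartogs' lemma and Cauchy's estimate on large circles give $p^*\le\e^{-NA+o(N)}$. Next, for any $r$,
\[
\mathbf m_a=-\oint_{|x|=r}x^aY\dd x+\sum_i\int_{\Gamma_i\cap\{|z|>r\}}z^af\,\Psi\kappa_i\dd z .
\]
Let $a=\nu+O(1)$, $\varepsilon>0$, and let $r$ be large. The last sum is $O(\e^{-cNr^{d+1}})$. On the circle we use the bases adapted to $u^0$, in which $Y=\sum_{j\ge1}e_j^*(s)\Psi c^j$. By \eqref{e-u1}, $u^*(e_j^*)\le-w_j-B'+\varepsilon$. With \eqref{e-saddle} this gives $|x^aY|\le\e^{-N(B'-2\varepsilon)}$ for large $N$. So $\mathbf m^*=\max_{a\le\nu+k_1}|\mathbf m_a|$ is at most $\e^{-NB'+o(N)}$ for any fixed $k_1$.

Now compute the polynomial $F_{d+1}$ from \eqref{e-col}, using the expansion $Y\sim-\frac1{2\pi\ii}\sum_{a\ge\nu}\mathbf m_ax^{-a-1}$ inside a sector. Each coefficient is a sum of boundedly many terms. Each term is the product of a bounded factor, one coefficient $p_{n-j}$, and $d$ entries of vectors $\mathbf m_{\nu+a}$. Here $j$ and $a$ are at most a number $k_1$ depending only on $d$. For $k_0\ge k_1$, Lemma \ref{l-wronski} therefore gives $p^*(\mathbf m^*)^d\ge\e^{-o(N)}$. Since $A+dB'=0$, we conclude that
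\[
p^*=\e^{-NA+o(N)},\qquad\mathbf m^*=\e^{-NB'+o(N)} .
\]

The polynomial $\tau^{-a}\mathcal T^ay^k$ is monic of degree $ad+k$. For $a=O(N)$, its $j$-th coefficient from the top is $O(N^j)$. By \eqref{e-ma}, the entries of $\tau^{-a}\mathbf m_a$ with $n\le ad+k\le n+k_0$ are thus obtained from the $\cL(Py^{n+j})$, $0\le j\le k_0$, by a unitriangular matrix of bounded size with polynomially bounded entries. For $k_0=d(k_1+1)$, \eqref{e-AB} now gives $m^*=\e^{-NB+o(N)}$. The theorem follows from \eqref{e-Pg} and Lemma \ref{l-mu}.
\end{proof}

\subsection{Duality}
Exchanging the roles of $x$ and $y$ gives a second Boutroux curve $\tilde\Sigma$ for $(t,V,W)$. The following is a large $N$ form of the spectral duality of \cite{BEH}.

\begin{proposition}\label{p-dual}
$\tilde\Sigma=\Sigma$. If $\kappa$ is Hermitian and $\theta$ is real, then $\Sigma$ is invariant under $(x,y)\mapsto(\bar y,\bar x)$.
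\end{proposition}
\begin{proof}
Let $Q(y)\ne0$ have degree at most $n$ and satisfy $\cL(x^kQ)=0$ for $k<n$. Put $\hat Q(x)c=\int_cQ\,\e^{N(W-xy)}\dd y$. Expanding $Q$ in the basis $\mathcal T^ay^k$ gives $\hat Q=\mathbf q(x)\Psi(x)$, where $\mathbf q\neq0$ is a row of polynomials of degree at most $\nu$. Normalize $\max_{|x|\le1}|\mathbf q|=1$. Define $\tilde Y$ like $Y$, with $\e^{NV}\hat Q$ in place of $f\Psi$. By orthogonality, $|x^n\tilde Y|\le\e^{CN}/\dist(x,\bigcup\Gamma_i)$. The formula
\[
\tilde s(x)(a,c)=\hat Q(x)(c+a\sigma_i)-a\,\e^{-NV}\tilde Y(x),\qquad x\in S_i,
\]
defines an entire $X^*$-valued function, with $\tilde s(e_0)=-\e^{-NV}\tilde Y$ and $\tilde s(e_j)=\mathbf q\Psi c^j$. So the dual form of Proposition \ref{p-section} applies. After normalization, $\hbar\log|\hat Q(x)c|\to u(x)(0,c)$ for $c\ne0$. On a suitable disk this limit is one of the harmonic weights $u_i$.

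Lemma \ref{l-wronski} with $x$ and $y$ exchanged, and Cramer's rule, give a non-zero operator $\sum_{b\le d+1}\tilde F_b(y)(\hbar\partial_y)^b$ of bounded degree which annihilates $Q\e^{NW}$. Normalize its coefficients and pass to a limit $\tilde F(x,y)=\sum\tilde F_b(y)x^b\ne0$. By Lemma \ref{l-symbol}, $\tilde F$ vanishes on $\tilde\Sigma$. The transformed operator $\sum\tilde F_b(-\hbar\partial_x)x^b$ annihilates $\hat Q(x)c$, so the same lemma gives $\tilde F(x,\eta_i(x))=0$. Thus $\tilde F$ also vanishes on $\Sigma$. By \eqref{e-curve}, both irreducible curves have equations of degree $d+1$ in $x$. Since $\deg_x\tilde F\le d+1$, they coincide.

In the Hermitian case we may take $Q=\bar P$. Then the measure of the exchanged problem is the mirror image of $\mu_t$, and $\tilde\Sigma$ is the mirror image of $\Sigma$.
\end{proof}

\section{The free energy}
\begin{thm}\label{t-free}
Suppose that for some $\theta_0$ and $t^0>0$ we have $|Z_n(\theta_0)|\ge\e^{-CnN}$ for large $N$ and $n\le t^0N$. Let $\cC$ be a cube centered at $\theta_0$ in a real affine subspace of $\C^{2d}$. Assume that the complex span of its directions contains the $t_1$-axis and the $\tilde t_1$-axis. Then, as $n/N\to t>0$:
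\begin{enumerate}
\item $N^{-2}\log|Z_n|\to F(t,\cdot)$ in $L^1(\cC)$;
\item there are sets $\mathcal X_N\subset\cC$ of measure at most $\e^{-\sqrt N}$, independent of $t$, such that along any sequence $\theta_N\to\theta$ in $\cC\setminus\mathcal X_N$
\[
\frac1N\log\Big|\frac{Z_{n+1}}{Z_n}\Big|\to\ell(t,\theta),\qquad\frac1N\log|P_n(x)|\to\int\log|x-z|\dd\mu_t(z)\quad\text{in }\Lloc .
\]
\end{enumerate}
\end{thm}

Theorem \ref{t-window} controls $m^*/p^*$, and we need $h_n=Z_{n+1}/Z_n=\cL(P_ny^n)$. The Toda equations express the discrepancy by logarithmic derivatives of the $Z_k$. These are small for most $\theta$, as in Nevanlinna theory.

\subsection{The Toda equations}
Put
\[
\Theta_n=N+\max_{k\le n,\ |\alpha|\le k_0}|\partial^\alpha Z_k/Z_k| ,
\]
where the derivatives are taken in $t_1$ and $\tilde t_1$.

\begin{lemma}\label{l-toda}
Let $n=O(N)$ and $Z_1,\dots,Z_{n+1}\ne0$. For $P=P_n$, both $p^*$ and $m^*/|h_n|$ lie between $1$ and $\Theta_{n+1}^C$.
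\end{lemma}
\begin{proof}
Differentiating the orthogonality relations gives
\[
P_{k+1}=(x+\hbar\partial_{t_1}-\hbar\partial_{t_1}\log h_k)P_k,\qquad\hbar\partial_{\tilde t_1}P_k=-\frac{h_k}{h_{k-1}}P_{k-1}.
\]
Let $p_{k,j}$ be the coefficient of $x^{k-j}$ in $P_k$, and let $m_{k,j}=\cL(P_ky^{k+j})/h_k$. Then $p_{k,0}=m_{k,0}=1$. Comparing coefficients in the first identity, and differentiating $h_km_{k,j}$ by means of the second, we obtain after summation over $k$
\begin{align*}
p_{n,j+1}&=\sum_{k<n}(\hbar\partial_{t_1}-\hbar\partial_{t_1}\log h_k)\,p_{k,j},\\
m_{n,j+1}&=\sum_{k\le n}(\hbar\partial_{\tilde t_1}+\hbar\partial_{\tilde t_1}\log h_k)\,m_{k,j}.
\end{align*}
So $p_{n,j}$ and $m_{n,j}$ are sums of $O(N^j)$ products of derivatives of the $\log Z_k$, $k\le n+1$, of total order $j$.
\end{proof}

Theorem \ref{t-window} holds along all convergent sequences of parameters, and $\ell$ is continuous. Hence
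\begin{equation}\label{e-key}
\big|\log|h_n|-N\ell(n/N,\theta)\big|\le o(N)+C\log\Theta_{n+1},
\end{equation}
uniformly for $\theta\in\cC$ and for $n/N$ in compact subsets of $(0,\infty)$.

\subsection{Logarithmic derivatives}
Identify $\cC$ with a cube in $\R^p$, and let $\cC^+\subset\C^p$ be the concentric ball of radius $10\operatorname{diam}\cC$. For an entire function $Z\not\equiv0$ put
\[
\mathsf T(Z)=2+\log\Big(\sup_{\cC^+}|Z|\Big/\sup_\cC|Z|\Big).
\]

\begin{lemma}\label{l-logder}
For $\lambda\ge2$ and $|\alpha|\le k_0$, outside a subset of $\cC$ of measure at most $1/\lambda$,
\[
\log|Z|\ge\log\sup_\cC|Z|-C\,\mathsf T(Z)\log\lambda,\qquad|\partial^\alpha Z/Z|\le(\lambda\mathsf T(Z))^C .
\]
The constant depends only on $\cC$ and $k_0$.
\end{lemma}
\begin{proof}
The first bound is Cartan's minimum modulus estimate \cite[Lecture 11]{Le}, applied on the lines through a maximum point of $|Z|$ in $\cC$ and integrated in polar coordinates.

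Fix a real direction $v$, and a line in this direction containing a point where the first bound holds. By Jensen's formula, $Z$ has at most $L=C\,\mathsf T(Z)\log\lambda$ zeros on the complexified line within $4\operatorname{diam}\cC$ of that point. By the Poisson--Jensen formula, $|\partial_v^j\log Z|\le CL\rho^{-j}$ at the points of $\cC$ on this line at distance at least $\rho\le1$ from these zeros. Take $\rho=1/(C\lambda L)$ and use Fubini's theorem. Mixed derivatives are linear combinations of derivatives in finitely many directions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-free}]
Fix $t^1>\max(t,t^0)$ and consider indices $k\le n_1=\lfloor t^1N\rfloor$. For large $N$, no $Z_k$ vanishes identically on $\cC$. Indeed, as a function of $\tilde t_1$, $Z_k$ is a non-zero multiple of the Wronskian of $\cL(1),\dots,\cL(x^{k-1})$. If this vanished identically, some $P\ne0$ of degree less than $n_1$ would satisfy $\cL(Py^j)=0$ at $\theta_0$ for all $j$. This contradicts $m^*\ne0$.

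The entries of $Z_k$ are at most $\e^{CN}$ on $\cC^+$, so $\log|Z_k|\le C_0kN$ there. Let $\tau_k$ be the mean of $C_0kN-\log|Z_k|$ over $\cC$, and $\tau^*=\max_{k\le n_1}\tau_k<\infty$. Then $\mathsf T(Z_k)\le2+\tau^*$. The second bound of Lemma \ref{l-logder}, with a union bound over $k$, gives
\begin{equation}\label{e-theta}
\int_\cC\log\Theta_{n_1}\le C\log(N+\tau^*).
\end{equation}
For $1\le k\le t^0N$ the hypothesis gives $\mathsf T(Z_k)\le CkN$. The first bound of the lemma then yields
\begin{equation}\label{e-small}
\int_\cC\big|\log|Z_k|\big|\le CkN\qquad(k\le t^0N).
\end{equation}
For the remaining $k$, \eqref{e-key} and \eqref{e-theta} give $\tau_{k+1}\le\tau_k+CN+C\log(N+\tau^*)$. Summing, we find
\[
\tau^*\le CN^2+CN\log(N+\tau^*),
\]
and therefore $\tau^*=O(N^2)$.

The right side of \eqref{e-theta} is thus $O(\log N)$. Integrate \eqref{e-key} over $\cC$ and sum over $\varepsilon N\le k<n$. This gives
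\[
N^{-2}\log|Z_n/Z_{\lceil\varepsilon N\rceil}|\to\int_\varepsilon^t\ell(s,\cdot)\dd s\quad\text{in }L^1(\cC).
\]
Part (i) follows as $\varepsilon\to0$, by \eqref{e-small} and the boundedness of $\ell$.

Let $\mathcal X_N$ be the union of the exceptional sets of Lemma \ref{l-logder} for all $Z_k\not\equiv0$, $k\ge1$, with $\lambda=2k^2\e^{\sqrt N}$. Its measure is at most $\e^{-\sqrt N}$. Outside it, $Z_k\ne0$ for $k\le n_1$ and $\log\Theta_{n_1}=O(\sqrt N)$. Part (ii) follows from Theorem \ref{t-window} and Lemma \ref{l-toda}.
\end{proof}

\subsection{The proof of Theorem \ref{t-main}}
Take $\kappa$ from Theorem \ref{t-cut}, $\Sigma_t$ from Proposition \ref{p-curve} and $\mu_t$ from Lemma \ref{l-mu}.

For $t<T$, Corollary \ref{c-cut} compares the partition functions. Together with Theorem \ref{t-window} it shows that the potential of $\mu_t$ equals $G_t-c_t$ in $\Omega_t$ up to a constant, and the constant is zero by the behavior at infinity. So $\mu_t(\Omega_t)=0$, and $E(z,V'+2\partial G_t)=0$ in $\Omega_t$. On $K_t$ we have $\partial(U-2G_t)=0$, that is, $V'+2\partial G_t=\bar z$. By continuity this proves (i). Part (ii) consists of Propositions \ref{p-whitham} and \ref{p-dual}.

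By Corollary \ref{c-cut}, the given parameter satisfies the hypothesis of Theorem \ref{t-free}. We apply that theorem to three families.

First take cubes in all of $\C^{2d}$. The plurisubharmonic functions $N^{-2}\log|Z_n|$ converge in $\Lloc$ to the continuous function $F$. Hartogs' lemma gives the upper bound in (iii).

Next take the family $V+ax$, $\bar V+\bar ay$ with $a\in\C$. For $a_N\to0$ outside $\mathcal X_N$, Theorem \ref{t-free}(ii) gives the limit of $P_n$, and $\log|h_k|=N\ell(k/N)+o(N)$ uniformly for $\varepsilon N\le k\le n$. By Corollary \ref{c-cut}, $|\log Z_{\lceil\varepsilon N\rceil}|\le C\varepsilon N^2$. Summing over $k$ and letting $\varepsilon\to0$ completes (iii).

Finally, $Z_n$ is unchanged when the roles of $x$ and $y$ are exchanged, and so is its limit $F$. Corollary \ref{c-tau} therefore applies to $W$ as well as to $V$. All partial derivatives of $F$ are continuous, so $F$ is $C^1$, and for real $\theta$
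\[
\mathrm dF=\ell\dd t+2\RE\sum_{k=1}^dv_k\dd t_k .
\]
Theorem \ref{t-free}(i) for the family of all real $\theta$ gives convergence in $\Lloc(\C^d)$. Differentiating it proves (iv).\hfill$\square$

\section{Discussion}
The cut-off model has an extension to all times. Its free energy is computed from a family of Boutroux curves, and this family obeys Darcy's law in the form \eqref{e-darcy} through cusps and changes of genus. For $t>T$ the extension is a complex integral and not a probability measure. The statements about eigenvalues accordingly concern holomorphic observables.

Several questions are left open. We have not shown that the support of $\mu_t$ is a tree for $t<T$. The averages of $\tr M^k$ are treated only for $k\le d$. Theorem \ref{t-cut} need not determine $\kappa$, and the continuation may depend on the choice. Finally, all limits for $t>T$ are at leading exponential order. The cubic case \cite{KT} suggests that the next terms contain a theta function of $\Sigma_t$, whose zeros would account for the sets $\mathcal X_N$.

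\end{document}
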